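\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\op}[1]{\mathsf{#1}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The embedding problem for graph groups]{On the embedding problem for\\ square-free graph groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which right-angled Artin groups occur as subgroups of a given one. Kambites proved that if a graph $\Gamma$ has no induced four-cycle, then $G(\Gamma)$ does not contain the group of the four-cycle. We construct a finite graph $\Gamma$ of this kind for which the set of all finite graphs $\Lambda$ such that $G(\Lambda)$ embeds in $G(\Gamma)$ is $\Sigma^0_2$-complete. In particular, the embedding problem for right-angled Artin groups is undecidable, and no recursively enumerable list of forbidden subgraphs completes Kambites' obstruction.
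\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

The \textit{graph group} or \textit{right-angled Artin group} $G(\Gamma)$ is generated by the vertices of a graph $\Gamma$, subject to the relations that adjacent vertices commute. The \textit{embedding problem} is to determine, for finite graphs $\Lambda$ and $\Gamma$, whether $G(\Lambda)$ is isomorphic to a subgroup of $G(\Gamma)$. Kambites \cite{Kambites} settled the case in which $\Lambda$ is the four-cycle $C_4$. He showed that if $\Gamma$ is \textit{square-free}, that is, has no induced four-cycle, then no four elements of $G(\Gamma)$ have commutation graph $C_4$.

This theorem has since been extended in several directions. Kim and Koberda \cite{KK} gave one necessary and one sufficient condition for an embedding in terms of extension graphs, and a complete criterion when $\Gamma$ has no triangles; Casals-Ruiz \cite{CasalsRuiz} showed that this criterion is decidable. It does not extend to all graphs \cite{CDK}. Katayama \cite{Katayama1,Katayama2} proved that the graphs $\Lambda$ for which an embedding of groups always forces an embedding of graphs are the complements of linear forests. Geometric forms of the obstruction to products of free groups are due to Genevois \cite{Genevois} and to Hagen and Sisto \cite{HagenSisto}. For square-free $\Gamma$, Abgrall, Gurieva and Horbez \cite{AGH} recently gave an algorithm which decides whether $G(\Lambda)$ embeds in some graph product of free abelian groups over $\Gamma$. They record as open the same question for $G(\Gamma)$ itself. Whether the general embedding problem is decidable was asked by Kim and Koberda \cite{KK}; see also Crisp, Sageev and Sapir \cite{CSS}.

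In this paper we answer both questions in the negative, and find the exact complexity of the problem. Our main result, Theorem~\ref{thm_main}, gives a \textit{single} finite square-free graph $\Gamma$ such that
$$\lbrace\, \Lambda \mid G(\Lambda) \text{ embeds in } G(\Gamma) \,\rbrace$$
is $\Sigma^0_2$-complete. This is the greatest complexity possible, since the general problem lies in $\Sigma^0_2$. It is attained already among those $\Lambda$ which occur as commutation graphs in $G(\Gamma)$, and which therefore escape every obstruction of the kind found by Kambites.

Two earlier undecidability results are close to ours. Kunc \cite{Kunc} proved that the embedding problem for graph \textit{monoids} is undecidable, working, as we do, with morphisms which send generators to products of commuting generators. Kazachkov \cite{Kazachkov} proved that the graph group of the five-cycle has undecidable subgroup membership problem. Like him, we encode a machine by arithmetic progressions, an idea going back to Minsky \cite{Minsky} and Conway \cite{Conway}, and we detect computations with a generator which centralises a free subgroup. The additional difficulty here is that we do not get to choose the subgroup. We must force every embedding into a prescribed shape, and even then we have no control over the exponents which it uses.

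The paper is arranged as follows. Section~\ref{sec_basics} collects notation and known results. In Section~\ref{sec_frames} we attach to a graph a \textit{frame}, whose group embeds in essentially only one way. In Section~\ref{sec_systems} we use frames to translate a problem about systems of rational counters into the embedding problem. Section~\ref{sec_machines} shows that the problem about counters is $\Sigma^0_2$-hard. Finally, in Section~\ref{sec_main} we deduce the main theorem and pose two questions.

\section{Graphs and Groups}\label{sec_basics}

In this section we fix our notation and recall the results on which we rely.

\subsection{Graphs}

Our graphs have no loops or multiple edges, and are finite except for those constructed in Lemma~\ref{lem_semidirect}. We write $V(\Gamma)$ for the vertex set of $\Gamma$ and $|\Gamma|$ for its size. The \textit{link} $\lk(x)$ is the set of neighbours of $x$, and the \textit{star} is $\st(x) = \lk(x) \cup \lbrace x \rbrace$. A \textit{clique} is a non-empty set of pairwise adjacent vertices. An \textit{embedding} of graphs is an isomorphism onto an induced subgraph.

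\subsection{Graph Groups}

For $X \subseteq V(\Gamma)$, the subgroup $G(X)$ generated by $X$ is the graph group of the subgraph induced by $X$, and deleting the other generators retracts $G(\Gamma)$ onto it. The \textit{support} $\supp(g)$ is the least $X$ with $g \in G(X)$. An element is \textit{cyclically reduced} if it has least length in its conjugacy class. We call non-trivial elements $p_1, \dots, p_r$ \textit{independent} if their supports are disjoint, and vertices from different supports are always adjacent.

\begin{theorem}[Servatius \cite{Servatius}]\label{thm_servatius}
Let $g \neq 1$ be cyclically reduced, and let $L$ be the set of vertices adjacent to all of $\supp(g)$. Then the centraliser of $g$ is $\langle p_1 \rangle \times \dots \times \langle p_r \rangle \times G(L)$, where the $p_i$ are independent elements whose supports are the components of the complement of the graph induced by $\supp(g)$. If $\supp(g)$ is a clique $Q$, then the centraliser is $G(\bigcap_{x \in Q} \st(x))$.
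\end{theorem}

The next three lemmas are standard; we include their short proofs.

\begin{lemma}\label{lem_abelian}
Every abelian subgroup of $G(\Gamma)$ is conjugate into a subgroup generated by independent elements.
\end{lemma}
\begin{proof}
We may suppose that the subgroup contains a cyclically reduced element $g \neq 1$, and so lies in the direct product of Theorem~\ref{thm_servatius}. Now apply induction on $|\Gamma|$ to its projection to $G(L)$.
\end{proof}

\begin{lemma}\label{lem_simultaneous}
Let $x$ and $y$ be equal or adjacent vertices. If $gxg^{-1}$ and $hyh^{-1}$ commute, then a single element conjugates $x$ to the first and $y$ to the second.
\end{lemma}
\begin{proof}
The conjugate of $y$ by $g^{-1}h$ lies in $G(\st(x))$, so is fixed by the retraction $\rho$ onto this subgroup. Hence $g\rho(g^{-1}h)$ is as required.
\end{proof}

\begin{lemma}\label{lem_semidirect}
Let $Y \subseteq V(\Gamma)$, and put $Y_x = Y \cap \lk(x)$ for $x \notin Y$. Let $\Gamma^Y$ be the graph whose vertices are the pairs $(x, gG(Y_x))$ with $x \notin Y$ and $g \in G(Y)$, two pairs being adjacent when their first entries are adjacent and their second entries intersect. Then $G(\Gamma) = G(\Gamma^Y) \rtimes G(Y)$, where $(x, gG(Y_x))$ is identified with $gxg^{-1}$.
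\end{lemma}
\begin{proof}
The group $G(Y)$ acts on $\Gamma^Y$ by left multiplication, and the stated identification defines a morphism from the semidirect product to $G(\Gamma)$. The map which fixes $Y$ and sends each other vertex $x$ to $(x, G(Y_x))$ respects the defining relations, and gives an inverse.
\end{proof}

We also use the fact that the Cayley graph of $G(\Gamma)$ is the $1$-skeleton of a CAT(0) cube complex, in which the cosets $gG(X)$ are convex; see \cite{Roller,Wise}. Each hyperplane $J$ divides $G(\Gamma)$ into two \textit{halves}. All edges $(h, hz)$ which cross $J$ have the same \textit{label} $z \in V(\Gamma)$ and give the same element $z_J = hzh^{-1}$. Two disjoint non-empty convex sets lie in opposite halves of some hyperplane, and finitely many pairwise intersecting convex sets have a common point.

\subsection{Commutation Graphs}

As in \cite{Kambites}, a group \textit{satisfies $\phi(\Lambda)$} if there is a map from $V(\Lambda)$ to the group under which two distinct vertices have commuting images exactly when they are adjacent. Clearly this holds if the group contains $G(\Lambda)$.

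\begin{theorem}[Kambites \cite{Kambites}]\label{thm_kambites}
If $\Gamma$ is square-free, then $G(\Gamma)$ does not satisfy $\phi(C_4)$.
\end{theorem}

\section{Frames}\label{sec_frames}

Our aim in this section is to enlarge a graph so as to gain control over embeddings. The use of non-separating stars for this purpose is modelled on the rigidity arguments of \cite{BKS,Huang}.

Let $\Delta$ be a square-free graph, and let $L_1, \dots, L_k$ be subsets of $V(\Delta)$, where $k \geq 3$. We assume that if two distinct non-adjacent vertices lie in some $L_j$, then they have no common neighbour in $\Delta$, and do not both lie in $L_l$ for any $l \neq j$.

Put $\mu = 2k+1$. We form a graph $\Gamma$ from $\Delta$ in two steps. First add disjoint cliques $A_1, \dots, A_\mu$ with $|A_i| = |\Delta| + \mu + i$, and join all of $A_i$ to all of $A_{i+1}$, reading subscripts modulo $\mu$. We call their union the \textit{ring}. Then add vertices $f_1, \dots, f_k$, called \textit{pins}, with
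$$\lk(f_j) = L_j \cup A_j \cup A_{j+k}.$$
We say that $f_j$ is \textit{attached to} $L_j$. The ring and the pins make up the \textit{frame} $F$. Notice that each $A_i$ is joined to at most one pin, and that the two cliques joined to a pin are at distance at least $3$ around the ring.

\begin{lemma}\label{lem_frame}
The graph $\Gamma$ is square-free. For every $z \in V(\Gamma)$, the set $F \setminus \st(z)$ induces a non-empty connected graph, and contains a neighbour of each $x \in F \cap \st(z)$ with $\st(x) \neq \st(z)$.
\end{lemma}
\begin{proof}
Both $\Delta$ and the ring are square-free, and no edge joins them, so an induced four-cycle would pass through a pin. But two non-adjacent neighbours of a pin have no other common neighbour.

If $z \in V(\Delta)$, then $F \cap \st(z)$ consists of pins, and the remaining claims are clear. If $z = f_j$, then deleting $\st(z)$ cuts the ring into two arcs, and every other pin is joined to both arcs. If $z \in A_i$, then one arc is left, and every pin is joined to it. In these two cases each deleted clique of the ring, other than one containing $z$, is joined to a remaining arc.
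\end{proof}

\begin{lemma}\label{lem_types}
Let $\theta : G(F) \to G(\Gamma)$ be an embedding. Then $\theta(G(A_i))$ is conjugate into $G(A_i)$ for each $i$, and $\theta(f)$ is conjugate to a power of $f$ for each pin $f$.
\end{lemma}
\begin{proof}
A clique which meets at most one of the $A_j$ has at most $|\Delta| + 2\mu + 1$ vertices. The abelian group $\theta(G(A_i \cup A_{i+1}))$ has rank at least $|\Delta| + 2\mu + 3$. By Lemma~\ref{lem_abelian} it is conjugate into a group generated by independent elements $p_1, \dots, p_r$, where $r$ is at least this large. Choose a vertex from each $\supp(p_l)$. The resulting clique meets two consecutive sets $A_j$ and $A_{j+1}$, and still does so after any one vertex is removed. Hence every $\supp(p_l)$ lies in $A_j \cup A_{j+1}$, and our group is conjugate into $G(A_j) \times G(A_{j+1})$.

An element of this product which lies in neither factor has abelian centraliser, whereas the elements of $\theta(G(A_i))$ do not. Since no group is a union of two proper subgroups, the conjugate of $\theta(G(A_i))$ lies in one factor. The same holds for $\theta(G(A_{i+1}))$, and the factors are different by considering rank. Thus $\theta(G(A_i))$ is conjugate into some $G(A_{\tau(i)})$. Abelianising shows that $\tau(i)$ is unique, and we have $\tau(i+1) = \tau(i) \pm 1$ modulo $\mu$. As $\mu$ is odd, these $\mu$ signs must agree, so $\tau$ is a permutation. Since $|A_{\tau(i)}| \geq |A_i|$ for all $i$, it is the identity.

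Now let $X$ and $X'$ be the stars of vertices in $A_j$ and $A_{j+k}$ respectively. By Theorem~\ref{thm_servatius}, $\theta(f_j)$ is conjugate into both $G(X)$ and $G(X')$. Conjugating it into $G(X)$ and applying the retraction onto $G(X)$, we see that it is conjugate into $G(X \cap X') = \langle f_j \rangle$.
\end{proof}

\begin{proposition}\label{prop_rigid}
Let $\theta : G(F) \to G(\Gamma)$ be an embedding. Then there is an element $g \in G(\Gamma)$ such that $\theta(f)$ is a non-trivial power of $gfg^{-1}$ for every pin $f$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem_types} and Theorem~\ref{thm_servatius}, each $x \in F$ has a conjugate $\hat{x}$ with the same centraliser as $\theta(x)$. When $x$ is a pin, we choose it so that $\theta(x)$ is a power of $\hat{x}$. Then $\hat{x}$ and $\hat{y}$ commute if and only if $x$ and $y$ do. Put
$$\Pi_x = \lbrace\, g \mid gxg^{-1} = \hat{x} \,\rbrace.$$
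This is a coset of $G(\st(x))$, and by Lemma~\ref{lem_simultaneous} it meets $\Pi_y$ whenever $x$ and $y$ are adjacent. We seek a point common to all the $\Pi_x$. By the facts on convex sets recalled above, it suffices to show that every hyperplane $J$ has a half which meets them all.

Let $z$ be the label of $J$. If $x \in F \setminus \st(z)$, then $\Pi_x$ contains no edge labelled $z$, and so lies in one half of $J$. By Lemma~\ref{lem_frame} this is the same half $J^+$ for all such $x$, and $J^+$ meets every $\Pi_x$ with $\st(x) \neq \st(z)$.

Suppose for a contradiction that $\st(x) = \st(z)$ and that $\Pi_x$ misses $J^+$. Choose distinct non-adjacent neighbours $y, y' \in F$ of $x$. Their stars differ from $\st(z)$, so each of $\Pi_y$ and $\Pi_{y'}$ meets both $J^+$ and $\Pi_x$, and hence contains an edge crossing $J$. It follows that $z_J$, like $\hat{x}$, commutes with the non-commuting elements $\hat{y}$ and $\hat{y}'$. By Theorem~\ref{thm_kambites}, $z_J$ commutes with $\hat{x}$. Lemma~\ref{lem_simultaneous} now gives $g \in \Pi_x$ with $gzg^{-1} = z_J$. But then every edge crossing $J$ lies in $gG(\st(z)) = \Pi_x$, which is the required contradiction.
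\end{proof}

\section{Counter Systems and Embeddings}\label{sec_systems}

A \textit{counter system} consists of a finite set $C$ of \textit{counters} and a set of \textit{moves}. A move is a pair $v = (K_v, W_v)$ with $\emptyset \neq K_v \subseteq W_v \subseteq C$. It is \textit{available} at a vector $\xi \in \Q^C$ if $\xi$ vanishes outside $W_v$. A \textit{weighting} assigns to each move $v$ a vector $\omega_v \in \Q^C$ with support exactly $K_v$.

Given a weighting, a \textit{run} is a sequence of steps
$$\xi_i = \xi_{i-1} + k_i \omega_{v_i} \qquad (1 \leq i \leq \ell, \ k_i \in \Q)$$
in which $v_i$ is available at $\xi_{i-1}$, or equivalently at $\xi_i$. A \textit{circuit} is a run with $\ell \geq 1$ and $\xi_0 = \xi_\ell = 0$, in which every $k_i$ is non-zero and consecutive moves are different. We call the system \textit{free} if some weighting admits no circuit.

A system has \textit{width $N$} if it comes with a partition of $C$ into sets $C_0, \dots, C_n$ of size $N$, where $n \geq 1$, such that each $W_v$ lies in some $C_{i-1} \cup C_i$. In this section we reduce freeness of systems of width $N$ to the embedding problem for one graph group.

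\subsection{The Target Graph}

Let $B_0$ and $B_1$ be disjoint sets of size $N$, with union $B$. For each pair $u = (K,W)$ with $\emptyset \neq K \subseteq W \subseteq B$, take a new copy $U_u = \lbrace c_u \mid c \in W \rbrace$ of $W$ and a new vertex $s_u$. Let $\Delta_0$ be the graph on all these vertices in which each $B \cup U_u$ and each $U_u \cup \lbrace s_u \rbrace$ is a clique, and which has no other edges. Form $\Delta$ by adding vertices $t_0$ and $t_1$ with links $B_0$ and $B_1$. A vertex whose link is a clique lies on no induced four-cycle. Removing such vertices in turn, we see that $\Delta$ is square-free.

Now form $\Gamma$ from $\Delta$ as in Section~\ref{sec_frames}, using the following pins:
\begin{itemize}
\item a pin $d$ attached to the set consisting of $t_0$, $t_1$ and all the $s_u$;
\item pins $e_0$ and $e_1$ attached to $\lbrace t_0 \rbrace$ and $\lbrace t_1 \rbrace$ respectively;
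\item two pins $f_Q$ and $f'_Q$ attached to each clique $Q$ of $\Delta_0$.
\end{itemize}
Only the first of these sets is not a clique, and its members have disjoint links in $\Delta$. So the assumption of Section~\ref{sec_frames} holds, and $\Gamma$ is a square-free graph depending only on $N$. Reading the subscripts of $B$, $t$ and $e$ modulo $2$, we have
$$\lk(t_i) = B_i \cup \lbrace d, e_i \rbrace, \qquad \st(d) \cap \st(e_i) = \lbrace t_i \rbrace, \qquad \st(f_Q) \cap \st(f'_Q) = Q.$$

\subsection{The Source Graph}

Fix a system of width $N$, with partition $C_0, \dots, C_n$. Take $n$ copies of the graph obtained from $\Gamma$ by deleting $t_0$ and $t_1$, and write $x^{(i)}$ for the $i$th copy of $x$. Let $\Omega$ be the graph obtained by identifying $x^{(i)}$ with $x^{(i+1)}$ whenever $1 \leq i < n$ and $x \in \lk(t_i)$. The map $x^{(i)} \mapsto x$ sends edges to edges, so each copy is an induced subgraph of $\Omega$. The next lemma is a form of the doubling construction in \cite{KK}.

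\begin{lemma}\label{lem_chain}
Suppose $g_1, \dots, g_n \in G(\Gamma)$ satisfy $g_i^{-1} g_{i+1} \in \langle t_i \rangle$. Then $x^{(i)} \mapsto g_i x g_i^{-1}$ defines a morphism $\eta : G(\Omega) \to G(\Gamma)$. If $g_i = t_1 \cdots t_{i-1}$ for all $i$, then $\eta$ is injective.
\end{lemma}
\begin{proof}
The first claim is immediate. For the second we apply Lemma~\ref{lem_semidirect} with $Y = \lbrace t_0, t_1 \rbrace$, so that $G(Y)$ is free. It suffices to show that $x^{(i)} \mapsto (x, g_i G(Y_x))$ embeds $\Omega$ in $\Gamma^Y$. Let $i \leq j$. If $x^{(i)}$ and $x^{(j)}$ have the same image, then $t_i, \dots, t_{j-1}$ all lie in $Y_x$, so $x^{(i)} = x^{(j)}$. If $x^{(i)}$ and $y^{(j)}$ have adjacent images, then $x$ is adjacent to $y$, and the reduced word $t_i \cdots t_{j-1}$ is a word over $Y_x$ followed by a word over $Y_y$. Hence $x^{(i)} = x^{(l)}$ and $y^{(j)} = y^{(l)}$ for some $l$, and these vertices are adjacent.
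\end{proof}

Let $D$ and $E$ be the sets of vertices of $\Omega$ coming from $\Delta_0$ and from the frame respectively, and let $S \subseteq D$ consist of all copies of the vertices $s_u$. All copies of $d$ coincide, and we call this vertex $d$ again. We identify $C_i$ with the set $B_i$ in the $i$th and $(i+1)$th copies, where these exist, so that the $i$th copy of $B$ is $C_{i-1} \cup C_i$. For each move $v$, choose $i$ with $W_v \subseteq C_{i-1} \cup C_i$. Then $v$ is one of the pairs $u$ for the $i$th copy, and we write $c_v$, $U_v$ and $s_v$ for the associated objects in that copy.

Let $Z$ be a set of new symbols $z_v$ and $z_{v,c}$, for each move $v$ and each $c \in W_v$. We assign to them the cliques
$$Q(z_v) = \lbrace s_v \rbrace \cup \lbrace c_v \mid c \in K_v \rbrace, \qquad Q(z_{v,c}) = \lbrace c, c_v \rbrace.$$
The graph $\Lambda$ has vertex set $E \cup Z$. Its edges within $E$ are those of $\Omega$. Its edges within $Z$ join $z_{v,c}$ to $z_{v,c'}$ for $c \neq c'$. A vertex $x \in E$ is joined to $z \in Z$ when $Q(z)$ lies in the link of $x$ in $\Omega$. In particular, $d$ has no neighbour in $Z$.

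We call a morphism $\psi : G(Z) \to G(D)$ \textit{standard} if $\supp(\psi(z)) = Q(z)$ for all $z \in Z$. This means that
$$\psi(z_{v,c}) = c_v^{\alpha(v,c)} c^{-\beta(v,c)}, \qquad \psi(z_v) = s_v^{\delta(v)} \prod_{c \in K_v} c_v^{\gamma(v,c)}$$
with all exponents non-zero, and any such exponents define a morphism. The \textit{weighting of $\psi$} is given by $\omega_v(c) = \beta(v,c)\gamma(v,c)/\alpha(v,c)$ for $c \in K_v$. For a vector $\xi$ supported in $W_v$ we write
$$[\xi] = \prod_{c \in W_v} c^{\xi(c)}, \qquad [\xi]_v = \prod_{c \in W_v} c_v^{\xi(c)}, \qquad T_v(\xi) = \prod_{c \in W_v} z_{v,c}^{\xi(c)/\beta(v,c)}$$
whenever the exponents are integers.

\begin{lemma}\label{lem_circuit}
If the weighting of a standard morphism $\psi$ has a circuit, then $\psi(w) \in G(S)$ for some $w \neq 1$.
\end{lemma}
\begin{proof}
Multiply the circuit by an integer so that all exponents below are integral, and put $w_i = T_{v_i}(\xi_{i-1})\, z_{v_i}^{k_i}\, T_{v_i}(\xi_i)^{-1}$. In $\psi(w_i)$ the letters of $U_{v_i}$ commute with everything present, and they cancel by the definition of the weighting. This leaves
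$$\psi(w_i) = [\xi_{i-1}]^{-1}\, s_{v_i}^{\delta(v_i) k_i}\, [\xi_i].$$
So $w = w_1 \cdots w_\ell$ has image in $G(S)$. Deleting the generators $z_{v,c}$ from $w$ leaves a non-empty reduced word in a free group, so $w \neq 1$.
\end{proof}

\begin{lemma}\label{lem_preimages}
Let $\psi$ be a standard morphism in which all the exponents $\alpha$, $\beta$ and $\delta$ equal $1$. Then
\begin{itemize}
\item[(i)] $\psi$ is injective;
\item[(ii)] $\psi^{-1}(G(Q)) = G(\lbrace z \mid Q(z) \subseteq Q \rbrace)$ for every clique $Q \subseteq D$;
\item[(iii)] if the weighting of $\psi$ has no circuit, then $\psi^{-1}(G(S))$ is trivial.
\end{itemize}
\end{lemma}
\begin{proof}
Let $H$ be the subgroup generated by the $z_{v,c}$. Applying $\psi$ and then deleting the counters sends $z_{v,c}$ to $c_v$. This is an embedding of graphs, so the composite map is injective on $H$. Suppose that $h \in H$ and $\psi(h) = [\xi]_u^{-1} [\zeta]_v$, for moves $u$ and $v$. It follows that $h = T_u(\xi)^{-1} T_v(\zeta)$, and so a counter $c$ has exponent sum $\xi(c) - \zeta(c)$ in $\psi(h)$. Therefore
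\begin{equation}\label{eq_transfer}
\psi(h) = [\xi]_u^{-1} [\zeta]_v \quad \text{implies that} \quad \xi = \zeta, \ \text{ and that } h = 1 \text{ if } u = v.
\end{equation}

The group $G(Z)$ is the free product of $H$ and the groups $\langle z_v \rangle$. So any element can be written as $w = h_0 z_{v_1}^{k_1} h_1 \cdots z_{v_\ell}^{k_\ell} h_\ell$, where $h_i \in H$, $k_i \neq 0$, and $h_i \neq 1$ whenever $v_i = v_{i+1}$. Then
\begin{equation}\label{eq_normal}
\psi(w) = \psi(h_0)\, s_{v_1}^{k_1} [k_1\omega_{v_1}]_{v_1} \psi(h_1) \cdots s_{v_\ell}^{k_\ell} [k_\ell\omega_{v_\ell}]_{v_\ell} \psi(h_\ell).
\end{equation}
Now $G(D)$ is an HNN extension of $G(D \setminus S)$ with stable letters $S$, in which $s_v$ centralises the associated subgroup $G(U_v)$. By \eqref{eq_transfer}, no non-trivial element of $H$ maps into $G(U_v)$, so \eqref{eq_normal} is reduced in the sense of HNN extensions. By Britton's lemma \cite[Section~IV.2]{LS}, all reduced expressions for $\psi(w)$ have the same sequence of stable letters. In particular each $s_{v_i}$ lies in the support of $\psi(w)$. Since $\psi$ is injective on $H$, this proves (i).

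For (ii), suppose $\psi(w) \in G(Q)$. If $\ell \geq 1$, then $Q \subseteq U_{v_1} \cup \lbrace s_{v_1} \rbrace$. So by (i), $w$ commutes with $z_{v_1}$, and hence is a power of it. If $\ell = 0$, then deleting the counters shows that $w$ is trivial or of the form $T_v(\xi)$. In either case $\supp(\psi(w))$ is the union of the $Q(z)$ with $z \in \supp(w)$. This gives one inclusion, and the other is clear.

For (iii), suppose $w \neq 1$ and $\psi(w) \in G(S)$. Then $\ell \geq 1$, and comparing stable letters gives $\psi(w) = s_{v_1}^{k_1} \cdots s_{v_\ell}^{k_\ell}$. Britton's lemma gives $\psi(h_0) \in G(U_{v_1})$, so $h_0 = 1$. Put $\xi_i = k_1\omega_{v_1} + \dots + k_i\omega_{v_i}$. We claim that for $1 \leq i \leq \ell$ the move $v_i$ is available at $\xi_i$, and
$$[\xi_i]_{v_i} \psi(h_i)\, s_{v_{i+1}}^{k_{i+1}} [k_{i+1}\omega_{v_{i+1}}]_{v_{i+1}} \cdots \psi(h_\ell) = s_{v_{i+1}}^{k_{i+1}} \cdots s_{v_\ell}^{k_\ell}.$$
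For $i = 1$ this follows from \eqref{eq_normal}. If it holds for some $i < \ell$, then Britton's lemma gives $[\xi_i]_{v_i} \psi(h_i) = [\zeta]_{v_{i+1}}$ for some $\zeta$ supported in $W_{v_{i+1}}$. By \eqref{eq_transfer} we have $\zeta = \xi_i$ and $v_i \neq v_{i+1}$. Commuting $[\zeta]_{v_{i+1}}$ past the power of $s_{v_{i+1}}$ and cancelling that power gives the claim for $i+1$. For $i = \ell$ the claim reads $[\xi_\ell]_{v_\ell} \psi(h_\ell) = 1$, so $\xi_\ell = 0$ by \eqref{eq_transfer}. Thus we have found a circuit.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm_reduction}
For every $N$ there is a finite square-free graph $\Gamma$ with the following property. From any counter system of width $N$ one can compute a finite graph $\Lambda$ such that $G(\Gamma)$ satisfies $\phi(\Lambda)$, and such that $G(\Lambda)$ embeds in $G(\Gamma)$ if and only if the system is free.
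\end{theorem}
\begin{proof}
Let $\Gamma$, $\Omega$ and $\Lambda$ be as above. By Lemma~\ref{lem_chain}, $G(\Omega)$ embeds in $G(\Gamma)$. Every integral weighting is the weighting of a morphism $\psi$ as in Lemma~\ref{lem_preimages}, and $\psi$ extends by the identity on $E$ to a morphism $\Psi : G(\Lambda) \to G(\Omega)$. By Lemma~\ref{lem_preimages}(i) and Theorem~\ref{thm_servatius}, distinct non-adjacent vertices of $\Lambda$ have non-commuting images. Hence $G(\Gamma)$ satisfies $\phi(\Lambda)$.

Suppose that the system is free. Clearing denominators, we may take the weighting of $\psi$ to have no circuit. We show that $\Psi$ is injective, using the decompositions
$$G(\Lambda) = G(\Lambda^Z) \rtimes G(Z), \qquad G(\Omega) = G(\Omega^D) \rtimes G(D)$$
of Lemma~\ref{lem_semidirect}. The morphism $\Psi$ is injective on $G(Z)$, and sends $(x, wG(Z_x))$ to $(x, \psi(w)G(D_x))$. So it suffices to check that this map embeds $\Lambda^Z$ in $\Omega^D$. For each $x \in E$ the set $D_x$ is empty, a clique or $S$, so Lemma~\ref{lem_preimages} gives $\psi^{-1}(G(D_x)) = G(Z_x)$. Hence the map is injective on vertices, and it clearly preserves adjacency. Suppose $(x, wG(Z_x))$ and $(y, w'G(Z_y))$ have adjacent images. Then $x$ and $y$ are adjacent. Since no two pins are adjacent, we may assume that $D_y$ is empty. Then $\psi(w') \in \psi(w)G(D_x)$, so $w' \in wG(Z_x)$, and the two vertices are adjacent, as required.

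Conversely, let $\theta : G(\Lambda) \to G(\Gamma)$ be an embedding. Applying Proposition~\ref{prop_rigid} to the $i$th copy of the frame gives an element $g_i$ such that $\theta(f^{(i)})$ is a non-trivial power of $g_i f g_i^{-1}$ for every pin $f$. The exponent is determined by abelianising. The $i$th and $(i+1)$th copies share $d$ and $e_i$, so $g_i^{-1}g_{i+1}$ centralises non-trivial powers of both, and hence lies in $\langle t_i \rangle$. Let $\eta$ be the resulting morphism of Lemma~\ref{lem_chain}.

Let $z \in Z$, and suppose $Q(z)$ is the $i$th copy of the clique $Q$ of $\Delta_0$. Then $g_i^{-1}\theta(z)g_i$ commutes with non-trivial powers of $f_Q$ and $f'_Q$, so its support is a non-empty subset $Q'$ of $Q$. It therefore commutes with $f_{Q'}$. As $\theta$ is injective, $z$ is adjacent to $f_{Q'}^{(i)}$, which forces $Q' = Q$. Thus $\theta$ agrees on $G(Z)$ with $\eta\psi$, for some standard morphism $\psi$.

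If the weighting of $\psi$ had a circuit, Lemma~\ref{lem_circuit} would give a non-trivial $w \in G(Z)$ such that $\psi(w)$ commutes with $d$. Since $\theta(d)$ is a power of $\eta(d)$, the elements $\theta(w)$ and $\theta(d)$ would commute. But $d$ has no neighbour in $Z$, so $w$ and $d$ do not commute. Hence there is no circuit, and the system is free.
\end{proof}

\section{Counter Systems and Computation}\label{sec_machines}

In this section we show that freeness is $\Sigma^0_2$-hard for systems of some fixed width. Our system simulates a machine, whatever the weighting. The weighting also determines a rational number $q$, and a circuit arises when the machine guesses $q^2$ correctly.

Let $\mathcal{E}_0, \mathcal{E}_1, \dots$ be a standard enumeration of the recursively enumerable sets of natural numbers, and put
$$\mathcal{N} = \lbrace\, n \mid \text{some integer } m \geq 2 \text{ does not lie in } \mathcal{E}_n \,\rbrace.$$
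Since totality is $\Pi^0_2$-complete \cite[Section~IV.3]{Soare}, the set $\mathcal{N}$ is $\Sigma^0_2$-complete.

\subsection{The Program}

Let $R_n$ be the set of pairs $(i,j)$ of positive integers such that either $i/j$ is not the square of an integer $m \geq 2$, or it is the square of such an integer lying in $\mathcal{E}_n$. These sets are non-empty and uniformly recursively enumerable, so $R_n = \lbrace (I(n,k), J(n,k)) \mid k \geq 0 \rbrace$ for some total recursive functions $I$ and $J$.

We use deterministic register machines \cite{Minsky}. In each non-halting state $p$, such a machine either increments a register and enters a state $p'$, or examines a register, decrementing it and entering $p'$ if it is positive, and entering $p''$ otherwise. These machines compute all recursive functions. So we may fix one, with a distinguished state $\op{test}$, which behaves as follows. Write $\chi(n,k)$ for the configuration with state $\op{test}$ and registers $(n, k, I(n,k), J(n,k), 0, \dots, 0)$. From the start state with registers $(n,0,\dots,0)$, the first visit to $\op{test}$ is at $\chi(n,0)$. From $\chi(n,k)$, the next visit is at $\chi(n,k+1)$. From every other configuration with state $\op{test}$, the machine eventually halts.

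We record the registers as the exponents of $2, 3, 5, 7, \dots$ in an integer $y$, and write $i(y)$ and $j(y)$ for the exponents of $5$ and $7$. Fix $n$. The \textit{nodes} are the states of the machine together with new symbols $p_0, \dots, p_{n-1}$, and $p_n$ denotes the start state. We use finitely many \textit{rules} of the form
$$(p,\, \alpha k + \beta) \to (p',\, \alpha' k + \beta') \qquad (k \in \Z),$$
with $\alpha, \alpha' \geq 1$. The \textit{input rules} are $(p_l, k) \to (p_{l+1}, 2k)$ for $0 \leq l < n$. An increment of the register with prime $\pi$ gives the rule $(p,k) \to (p', \pi k)$. An examination of it gives $(p, \pi k) \to (p', k)$, together with $(p, \pi k + \beta) \to (p'', \pi k + \beta)$ for $0 < \beta < \pi$.

Regard the instances of the rules as the edges of a graph on the pairs $(p,y)$ with $y \in \Z$, possibly with loops and multiple edges. Let $\mathcal{T}$ be the component of $(p_0, 1)$, ignoring directions. Every $y$ occurring in $\mathcal{T}$ is a product of powers of the register primes.

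\begin{lemma}\label{lem_program}
The graph $\mathcal{T}$ is a tree. Each of its vertices $(\op{test}, y)$ has $(i(y), j(y)) \in R_n$, and every pair in $R_n$ arises in this way on the forward path from $(p_0,1)$.
\end{lemma}
\begin{proof}
Each vertex has at most one outgoing edge. So the forward paths from any two vertices of $\mathcal{T}$ merge, and any cycle is a directed cycle. The forward path from $(p_0,1)$ reaches $(p_n, 2^n)$ and then visits $\chi(n,0), \chi(n,1), \dots$, so it never enters a cycle. A configuration with state $\op{test}$ whose forward path merges with this one cannot lead to a halt, so is some $\chi(n',k)$. Comparing later visits to $\op{test}$ gives $n' = n$.
\end{proof}

\subsection{The System}

We take three \textit{tracks}, with disjoint sets of counters. At each \textit{location} $l = 0, \dots, n$, a track has counters $o_l$, $o'_l$, $r_{l,h}$ and $x_{l,h}$, where $h = 0,1,2$. The track is a graph whose vertices, called \textit{positions}, are sets of these counters. It is the union of the following paths, called \textit{operations}:
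\begin{align*}
\op{shift} &: \ \lbrace o_l \rbrace,\ \lbrace o'_l \rbrace,\ \lbrace o_{l+1} \rbrace \qquad (l < n); \\
\op{open} &: \ \lbrace o_l \rbrace,\ \lbrace o'_l \rbrace,\ \lbrace r_{l,0}, x_{l,0} \rbrace; \\
a &: \ \lbrace r_{l,0}, x_{l,0} \rbrace,\ \lbrace r_{l,0}, x_{l,1} \rbrace,\ \lbrace r_{l,0}, x_{l,2} \rbrace,\ \lbrace r_{l,0}, x_{l,0} \rbrace; \\
b &: \ \lbrace r_{l,0}, x_{l,0} \rbrace,\ \lbrace r_{l,1}, x_{l,0} \rbrace,\ \lbrace r_{l,2}, x_{l,0} \rbrace,\ \lbrace r_{l,0}, x_{l,0} \rbrace.
\end{align*}
The track is \textit{closed} at $\lbrace o_l \rbrace$ and \textit{open} at $\lbrace r_{l,0}, x_{l,0} \rbrace$; these are its \textit{rest positions}. Operations are composed from left to right, inverses denote reversed paths, and a subscript indicates the track. We put
$$\op{close} = \op{open}^{-1}, \qquad \kappa = a_3^{-1} b_3 a_3 b_3^{-1}, \qquad \kappa' = a_3^{-2} \kappa^{-1} a_3^2.$$

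Next we build a finite graph $P$, each vertex of which carries a position of each track. An edge of $P$ is either \textit{idle}, changing no position, or \textit{active}, moving one track along an edge while the other two are at rest. Thus a sequence of operations describes a path of active edges.

We begin with the nodes. Give $p_l$ location $l$, and every state of the machine location $n$. At a node, tracks $1$ and $3$ are open and track $2$ is closed, all at the location of the node. For each rule we add a new path $P_0P_1P_2$ from $p$ to $p'$, with new cycles $O_1$ and $O_2$ attached at the ends of $P_0$ and $P_1$ respectively. They are as follows, where the operations in brackets occur only for input rules:
\begin{align*}
P_0 &= \op{open}_2\ a_1^{-\beta}, & O_1 &= a_1^{-\alpha}\ a_2, \\
P_1 &= \op{close}_1\ [\op{shift}_1]\ \op{open}_1\ a_1^{\beta'}, & O_2 &= a_2^{-1}\ a_1^{\alpha'}, \\
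P_2 &= \op{close}_2\ [\op{shift}_2\ \op{close}_3\ \op{shift}_3\ \op{open}_3]\ \kappa^{\epsilon} (\kappa')^{\epsilon'}.
\end{align*}
Here $\epsilon, \epsilon' \in \lbrace -1, 0, 1 \rbrace$ are the changes which the rule makes to $i(y)$ and $j(y)$. We add a \textit{root} $p_*$, with all tracks closed at location $0$, and a path $\op{open}_1\ a_1\ \op{open}_3$ from it to $p_0$. At $\op{test}$ we attach a path $\op{close}_3$, called the \textit{exit}, and at its far end we attach two triangles of idle edges. Finally, we insert two idle edges before and after each active edge.

Give every vertex of $P$ its own \textit{control counter}, except that the two ends of an active edge share one. Let $X(p)$ consist of the control counter of the vertex $p$ and the counters in its three positions. The \textit{sides} of an edge $pp'$ are the non-empty sets $X(p) \setminus X(p')$ and $X(p') \setminus X(p)$.

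We now define the system $\mathcal{S}_n$. Every edge of $P$ carries a move. Each idle edge has a move of its own, while active edges over the same edge of the same track share a move. Edges carrying the same move $v$ have the same sides, which we call the sides of $v$. The set $K_v$ is the union of these sides, except that for the last edge of an operation $b$ we also include $x_{l,0}$. The set $W_v$ is the union of $X(p) \cup X(p')$ over the edges $pp'$ carrying $v$. There is one further move $\sigma$, with $K_\sigma = W_\sigma = X(p_*)$.

\begin{lemma}\label{lem_width}
After adding unused counters, the systems $\mathcal{S}_n$ have a common width $N$, with partitions computable from $n$.
\end{lemma}
\begin{proof}
Give the control counter of a node the location of that node, and those added for a rule the location of its source. Those added with the root and the exit have locations $0$ and $n$ respectively. The number of counters at each location is then bounded independently of $n$. For each edge $pp'$, the set $X(p) \cup X(p')$ lies within two consecutive locations. Since all edges carrying $v$ have the same sides, $W_v$ lies within three consecutive locations. So we may let $C_i$ consist of the counters at locations $2i$ and $2i+1$, suitably padded.
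\end{proof}

\begin{lemma}\label{lem_local}
Let $v \neq \sigma$ be a move and let $p$ be a vertex of $P$.
\begin{itemize}
\item[(i)] If $X(p) \subseteq W_v$, then an edge at $p$ carries $v$. If $X(p) \subseteq W_\sigma$, then $p = p_*$.
\item[(ii)] If $u \neq v$ is a move, then $W_u$ does not meet both sides of $v$.
\end{itemize}
\end{lemma}
\begin{proof}
For a move on active edges, (i) follows by looking at the control counter of $p$. For an idle edge or for $\sigma$, the set $W$ in question meets each track in a single position. No position contains another, and a vertex is determined by its positions and control counter, so (i) holds again.

For (ii), suppose first that $v$ is carried by an idle edge, so that its sides are two control counters. No other idle edge has the same pair, at most one of the two belongs to an active edge, and $W_\sigma$ contains only one control counter. This proves the claim in this case. Now suppose $v$ lies over an edge of a track. The part of $W_u$ in this track is a single position, a union of rest positions, or the union of the ends of a different edge. From the list of operations, no such set meets both sides of $v$.
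\end{proof}

\subsection{The Simulation}

Fix a weighting. A \textit{placement over $p$} is a pair $(p, \xi)$, where $\xi$ is a vector supported in $X(p)$ and non-zero on all counters of $X(p)$ except possibly those of the form $x_{l,h}$. To \textit{traverse} an edge $pp'$ carrying $v$ is to add a multiple of $\omega_v$ so as to obtain a placement over $p'$. This is a step of a run. The multiple is unique if it exists, since it must clear the side $X(p) \setminus X(p')$, and the step is reversible. It does exist whenever that side is a single counter, that is, everywhere except at the first active edge of $\op{close}$.

The \textit{ratio} of an open track is $\lambda = \xi(x_{l,0})/\xi(r_{l,0})$. The following facts are immediate, with constants depending only on the weighting, the track and the location.
\begin{itemize}
\item The operation $\op{open}$ produces a fixed ratio $\lambda_0 \neq 0$, and $\op{close}$ can be traversed if and only if the ratio is $\lambda_0$.
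\item The operation $a$ multiplies the ratio by a constant $q \in \Q \setminus \lbrace 0 \rbrace$, and $b$ applies an invertible affine map to it.
\item An operation on one track does not affect the others. An idle edge affects no track, and multiplies the value of the control counter by a non-zero constant.
\end{itemize}
A commutator of affine maps of $\Q$ is a translation. So $\kappa$ adds a constant $\nu$ to the ratio of track $3$, and $\kappa'$ adds $-q^2\nu$.

We say that an open track \textit{holds} $y \in \Z$ if its ratio is $\lambda_0 q^y$. A placement over a node $p$ \textit{encodes} the vertex $(p,y)$ of $\mathcal{T}$ if track $1$ holds $y$ and track $3$ has ratio
\begin{equation}\label{eq_ratio}
\lambda_0 + \bigl(i(y) - q^2 j(y)\bigr)\nu.
\end{equation}

\begin{proposition}\label{prop_notfree}
If $n \notin \mathcal{N}$, then every weighting of $\mathcal{S}_n$ has a circuit.
\end{proposition}
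\begin{proof}
Use $\sigma$ to pass from $0$ to the placement $(p_*, \omega_\sigma)$, and continue to $p_0$. The resulting placement encodes $(p_0,1)$. We now follow the forward path in $\mathcal{T}$. To apply a rule to $(p, \alpha k + \beta)$, traverse $P_0 O_1^k P_1 O_2^k P_2$. Tracks $1$ and $2$ hold $0$ when they are to be closed. So does track $3$ during the input rules, where $i(y) = j(y) = 0$. Hence the traversal is possible, and its result encodes $(p', \alpha' k + \beta')$.

Let $q$ be the constant of track $3$ at location $n$. Since $n \notin \mathcal{N}$, the set $R_n$ contains all pairs of positive integers. So by Lemma~\ref{lem_program} we reach a placement encoding $(\op{test}, y)$ with $i(y)/j(y) = q^2$. By \eqref{eq_ratio} we can traverse the exit. Now go around the commutator of the two triangles. Each triangle multiplies the control value by a constant, so we return to the same placement. Finally, retrace the earlier steps back to $0$.

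Consider the product of the terms $v_i^{k_i}$ along this run, in the free product of one copy of $\Q$ for each move. It is conjugate to the reduced word of length twelve coming from the triangles, and so is non-trivial. Hence repeatedly deleting steps with $k_i = 0$ and merging consecutive steps with the same move leaves a non-empty run, which is a circuit.
\end{proof}

For the converse, suppose $m \geq 2$ does not lie in $\mathcal{E}_n$, and let $\pi$ be a prime not dividing $m$. Orient the edges of the tracks as in the list of operations, and the idle edges arbitrarily. Let $\omega_\sigma$ be $1$ on $X(p_*)$, and let every other $\omega_v$ be $-1$ on its initial side and $1$ on its terminal side, with one exception: the coefficient of $x_{l,0}$ for the last edge of $\op{open}$, $a$ and $b$ is $1/\pi$, $m$ and $1$ respectively. Then $b$ adds $1$ to the ratio, and everywhere
$$\lambda_0 = 1/\pi, \qquad q = m, \qquad \nu = m - 1 \neq 0.$$
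Let $\mathcal{P}$ be the graph of all placements reachable from $(p_*, \omega_\sigma)$, with the traversals as edges.

\begin{lemma}\label{lem_tree}
Every placement $(p,\xi)$ in $\mathcal{P}$ has support exactly $X(p)$, and only one lies over $p_*$. Moreover, $\mathcal{P}$ is a tree.
\end{lemma}
\begin{proof}
Each traversal preserves the property that the counters $x_{l,h}$ in $X(p)$ have $\pi$-adic valuation $-1$, and that all other counters in $X(p)$ have value $1$. This proves the first sentence, and shows that at most one placement in $\mathcal{P}$ encodes any given vertex of $\mathcal{T}$. Since $b$ is used only on track $3$, each of tracks $1$ and $2$ holds a unique integer whenever it is open.

Consider the part of $\mathcal{P}$ lying over the path and cycles added for one rule, regarding the two ends as distinct. Components over $P_0$, $P_1$ or $P_2$ are paths which project injectively. Components over $O_1$ or $O_2$ are infinite lines, because each turn changes the integer held by track $2$. From a line over $O_1$, we can pass back through $P_0$ only where track $2$ holds $0$, and on through $P_1$ only where track $1$ holds $0$. From a line over $O_2$, we can pass back through $P_1$ only where track $1$ holds $\beta'$, and on through $P_2$ only where track $2$ holds $0$. Since $\alpha, \alpha' \neq 0$, each of these conditions holds at no more than one point of the line over the attaching vertex.

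It follows that each component over the rule is a tree, with at most one placement over each end. If it has both, then in these two placements track $1$ holds $\alpha k + \beta$ and $\alpha' k + \beta'$ for some $k \in \Z$, and the ratios of track $3$ differ by $(\epsilon - m^2\epsilon')\nu$. So if one of them encodes a vertex of $\mathcal{T}$, the other encodes its neighbour along an instance of this rule.

If $(\op{test}, y)$ is a vertex of $\mathcal{T}$, then $(i(y), j(y)) \in R_n$ by Lemma~\ref{lem_program}, so $i(y) \neq m^2 j(y)$. By \eqref{eq_ratio}, the exit cannot be traversed from a placement encoding this vertex. By induction along paths from the root, every placement of $\mathcal{P}$ over a node therefore encodes a vertex of $\mathcal{T}$, and the two triangles are never reached. Thus $\mathcal{P}$ is obtained from a subtree of $\mathcal{T}$ by replacing edges with trees and attaching further trees at single vertices.
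\end{proof}

\begin{proposition}\label{prop_free}
If $n \in \mathcal{N}$, then $\mathcal{S}_n$ is free.
\end{proposition}
\begin{proof}
Suppose for a contradiction that the weighting just defined has a circuit $\xi_0, \dots, \xi_\ell$. The vector $\xi_1$ has support $K_{v_1}$, so $\ell \geq 2$, and a different move $v_2$ is available at $\xi_1$. By Lemma~\ref{lem_local}(ii) we must have $v_1 = \sigma$. Rescaling the circuit, we may assume that $\xi_1 = \omega_\sigma$.

Suppose that $\xi_1, \dots, \xi_i$ are the vectors along a path without backtracking in $\mathcal{P}$, from $(p_*, \omega_\sigma)$ to $(p, \xi_i)$, whose edges carry $v_2, \dots, v_i$. By Lemma~\ref{lem_tree}, $\xi_i$ has support $X(p)$, so $i < \ell$. If $v_{i+1} = \sigma$, then $p = p_*$ by Lemma~\ref{lem_local}(i). By Lemma~\ref{lem_tree} this forces $i = 1$, contradicting $v_2 \neq v_1$. Hence $v_{i+1}$ is carried by an edge $pp'$. The vector $\xi_{i+1}$ is non-zero on the side $X(p') \setminus X(p)$, so $i + 1 < \ell$, and a different move $v_{i+2}$ is available at $\xi_{i+1}$. By Lemma~\ref{lem_local}(ii), $\xi_{i+1}$ vanishes on the other side. So this step traverses $pp'$, and it does not backtrack because $v_{i+1} \neq v_i$. By induction $i < \ell$ for every $i$, which is absurd.
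\end{proof}

\section{The Embedding Problem}\label{sec_main}

We are now in a position to prove our main theorem.

\begin{theorem}\label{thm_main}
There is a finite square-free graph $\Gamma$ such that the set of finite graphs $\Lambda$ for which $G(\Lambda)$ embeds in $G(\Gamma)$ is $\Sigma^0_2$-complete under many-one reductions. Moreover, the reduction can be chosen to produce only square-free graphs $\Lambda$ such that $G(\Gamma)$ satisfies $\phi(\Lambda)$.
\end{theorem}
\begin{proof}
For any finite $\Lambda$ and $\Gamma$, an embedding exists if and only if there is an assignment of words to the vertices of $\Lambda$ such that each word is trivial in $G(\Lambda)$ exactly when its image is trivial in $G(\Gamma)$. The word problem is uniformly decidable in graph groups, so this condition is $\Sigma^0_2$.

Let $N$ be given by Lemma~\ref{lem_width}, let $\Gamma$ be the corresponding graph of Theorem~\ref{thm_reduction}, and let $\Lambda_n$ be the graph computed from $\mathcal{S}_n$. By Propositions~\ref{prop_notfree} and~\ref{prop_free}, $G(\Lambda_n)$ embeds in $G(\Gamma)$ if and only if $n$ lies in the $\Sigma^0_2$-complete set $\mathcal{N}$. Finally, $G(\Gamma)$ satisfies $\phi(\Lambda_n)$ for all $n$, so each $\Lambda_n$ is square-free by Theorem~\ref{thm_kambites}.
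\end{proof}

\begin{corollary}
No algorithm decides whether one graph group embeds in another. This remains true for a fixed square-free target, and for algorithms with an oracle for the halting problem.
\end{corollary}

The class of graphs $\Lambda$ such that $G(\Lambda)$ embeds in a given $G(\Gamma)$ is closed under taking induced subgraphs, and so is defined by a list of forbidden ones. When $\Gamma$ is square-free, Theorem~\ref{thm_kambites} shows that $C_4$ is forbidden. Since neither a $\Sigma^0_2$-complete set nor its complement is recursively enumerable, the list cannot in general be completed effectively.

\begin{corollary}
For the graph $\Gamma$ of Theorem~\ref{thm_main}, the class of graphs $\Lambda$ such that $G(\Lambda)$ embeds in $G(\Gamma)$ is not defined by any recursively enumerable list of forbidden induced subgraphs. Nor is it the class of finite induced subgraphs of any recursive graph.
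\end{corollary}

We end with two questions which our methods leave open. The embedding problem is decidable for targets without triangles \cite{CasalsRuiz,KK}, whereas our graph $\Gamma$ has very large cliques.

\begin{question}
Is the embedding problem decidable for targets with no clique on four vertices?
\end{question}

We have fixed the target, while the theorems of Kambites and Katayama fix the source.

\begin{question}
Is there a finite graph $\Lambda$ for which it is undecidable, given $\Gamma$, whether $G(\Lambda)$ embeds in $G(\Gamma)$?
\end{question}

\end{document}
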